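\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\reg}{\operatorname{reg}}

\title{Linear groups in the automorphism group of a full shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the finitely generated linear group $\SL_3(\F_p[u,v])$ does not embed in the automorphism group of a full shift, nor in that of any one-dimensional subshift with dense periodic points. More generally, if $R$ is a finitely generated commutative $\F_p$-algebra and $n \geq 3$, then $\SL_n(R)$ embeds in the automorphism group of a full shift if and only if $R$ has Krull dimension at most one. To our knowledge these are the first finitely generated linear groups known not to be groups of cellular automata, and some of them are finitely presented. The main step is to show that in every action of $\SL_3(\F_p[u,v])$ on a subshift, an elementary matrix with an entry of degree $r$ has radius $O(r)$, although most such matrices have word length $\Omega(r^2)$.
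\end{abstract}

\section{Introduction}

Let $\Sigma$ be a finite alphabet with at least two letters. The homeomorphisms of $\Sigma^\Z$ that commute with the shift are the reversible cellular automata, and they form the group $\Aut(\Sigma^\Z)$. Following Salo \cite{Sa23}, we write
\[ \mathcal{G} = \{ G \mbox{ group} \;|\; G \hookrightarrow \Aut(\Sigma^\Z) \} \]
and call the members of $\mathcal G$ \emph{groups of cellular automata}. This class does not depend on $\Sigma$ and is closed under commensurability \cite{KiRo90}. Describing it is a problem that goes back to \cite{He69,BoLiRu88}.

Many groups have been shown to lie in $\mathcal G$, among them the right-angled Artin groups \cite{KiRo90}, wreath products such as $\Z_2 \wr \Z^n$ and $\Z \wr \Z$ \cite{Sa20,Sa23}, and groups with distortion elements \cite{CaSa22}. Far fewer have been excluded. The restrictions listed in \cite{Sa23} are countability, residual finiteness, and a co-NP bound on word problems. Salo has since excluded the groups of all reversible cellular automata on free groups and in higher dimensions \cite{Sa25}, which are very far from linear.

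Finitely generated linear groups satisfy the listed restrictions with much room to spare. Their word problems are solvable in logarithmic space \cite{LiZa77,Si79}, and their residual finiteness growth is polynomial \cite{BoMc15}. The concrete test cases raised in \cite{KiRo90,CFKP18,Sa23}, such as the Heisenberg group, $\mathrm{BS}(1,2)$ and $\SL_3(\Z)$, are all linear. Some higher-rank linear groups belong to $\mathcal G$ for a simple reason: $\GL_n(\F_p[t])$ acts on $(\F_p^n)^\Z$, with $t$ acting as the shift. This suggests asking whether every finitely generated linear group is in $\mathcal G$.

We show that the answer is no. Write $e_{ij}(f)$ for the elementary matrix with entry $f$ in position $(i,j)$.

\begin{theorem}
\label{thm:Main}
Let $p$ be a prime, and let $X \subset \Sigma^\Z$ be a subshift with dense periodic points. The kernel of every homomorphism $\SL_3(\F_p[u,v]) \to \Aut(X)$ contains $e_{13}(P)$ for some nonzero polynomial $P$. In particular, $\SL_3(\F_p[u,v]) \notin \mathcal G$.
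\end{theorem}

This covers all transitive shifts of finite type and all transitive sofic shifts. It leads to a complete classification for commutative $\F_p$-algebras. Let $E_n(R)$ be the group generated by the elementary $n \times n$ matrices over $R$.

\begin{theorem}
\label{thm:Classification}
Let $R$ be a finitely generated commutative $\F_p$-algebra, let $n \geq 3$, and let $E_n(R) \leq G \leq \GL_n(R)$. Then $G \in \mathcal G$ if and only if $R$ has Krull dimension at most $1$.

Moreover, for any such $R$ and any homomorphism $E_n(R) \to \Aut(\Sigma^\Z)$, there is an ideal $I$ such that $R/I$ has Krull dimension at most $1$ and all $e_{ij}(f)$ with $f \in I$ lie in the kernel.
\end{theorem}

\begin{corollary}
\label{cor:FP}
The group $\SL_5(\F_p[u,v])$ is linear and finitely presented, and none of its finite-index subgroups is in $\mathcal G$.
\end{corollary}

So even a logarithmic-space word problem together with polynomial residual finiteness growth does not put a finitely presented group in $\mathcal G$. Nor is the obstruction a matter of the ring being large: for the free associative algebra we have $E_3(\F_p\langle u,v\rangle) \in \mathcal G$ (Example~\ref{ex:Free}). Since $\SL_3(\F_p[u,v])$ acts faithfully on $(\F_p^3)^{\Z^2}$ by cellular automata, it is also a linear witness to the difference between one and two dimensions.

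The reason to expect Theorem~\ref{thm:Main} is a dimension count. If $u$ and $v$ act as commuting linear cellular automata, then the polynomials of degree $r$ form a space of dimension about $r^2/2$, but they act with radius $O(r)$. This forces a polynomial relation between $u$ and $v$. An abstract embedding need not respect any linear structure, and the radius of a product is in general bounded only by the sum of the radii. This gives $O(r^2)$, which is useless for the count. Our main technical result recovers the linear bound, with no assumption on the subshift.

\begin{theorem}
\label{thm:Linear}
Let $\SL_3(\F_p[u,v])$ act by automorphisms on a subshift $X \subset \Sigma^\Z$. There is a constant $C$ such that $e_{ij}(f)$ has radius at most $C(1+\deg f)$ for every nonzero $f$.
\end{theorem}

The proof has two stages. In Section~\ref{sec:Commuting} we show that a product of many commuting automorphisms of order $p$ can have radius much smaller than the sum of the radii. We track the first place where two configurations differ. To move this place steadily in one direction, the configurations would have to record near it which factors have already been applied, and there is no room for that. This gives the bound $O(r^{31/16})$. In Section~\ref{sec:Main} we use the relation $[e_{12}(f),e_{23}(g)] = e_{13}(fg)$ to show that this bound improves itself to $O(r)$. Sections~\ref{sec:Functionals} and~\ref{sec:Periodic} then extract the polynomial $P$ from the action on periodic points.

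Several ingredients have precedents. Cyr, Franks, Kra and Petite \cite{CFKP18} obtain obstructions for zero-entropy subshifts by comparing radius with complexity. Lemma~\ref{lem:Commuting} combines the Margulis--Russo formula with the principle, due to Chatterjee and Dembo \cite{ChDe16} and developed by Eldan \cite{El18}, that a function on a product space is strongly constrained if its gradient takes few values. Lemma~\ref{lem:Horner} is the usual Horner scheme for unipotent matrices, as in \cite{LMR00}. Lemma~\ref{lem:Davis} is a weak form of a theorem of Davis \cite{Da85}, and we include a proof.

We do not settle the case of characteristic zero, because our argument needs the polynomials of bounded degree to form a finite group.

\begin{question}
Is $\SL_3(\Z[u])$ in $\mathcal G$?
\end{question}

We expect not. The groups $\SL_3(\Z)$ and $\mathrm{BS}(1,2)$ come from rings of Krull dimension $1$, so no obstruction of the present kind applies to them.

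\begin{question}
Is every finitely generated solvable linear group in $\mathcal G$? Does $\SL_3(\F_p[u,v])$ act faithfully on some one-dimensional subshift whose periodic points are not dense?
\end{question}

\section{Definitions}

A \emph{subshift} is a closed set $X \subset \Sigma^\Z$ invariant under the shift $\sigma$ and its inverse. Its \emph{automorphisms} are the homeomorphisms of $X$ commuting with $\sigma$. The \emph{radius} $\rad \alpha$ of an automorphism is the least $r \geq 0$ such that both $(\alpha x)_0$ and $(\alpha^{-1}x)_0$ are determined by $x_{[-r,r]}$. It is finite \cite{He69}, and
\[ \rad(\alpha^{-1}) = \rad \alpha, \qquad \rad(\alpha\beta) \leq \rad\alpha + \rad\beta. \]

We write $[\alpha,\beta] = \alpha\beta\alpha^{-1}\beta^{-1}$. For distinct $i,j,k$ we have
\[ e_{ij}(f)e_{ij}(g) = e_{ij}(f+g), \qquad [e_{ij}(f),e_{jk}(g)] = e_{ik}(fg). \]
For $n \geq 3$, any $e_{ij}(f)$ is conjugate to $e_{13}(\pm f)$ by a signed permutation matrix in $E_n(\F_p)$. Consequently, if $K$ is a normal subgroup of $E_n(R)$, then
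\begin{equation}
\label{eq:Level}
\{f \in R \;|\; e_{13}(f) \in K\}
\end{equation}
is an ideal, and $e_{ij}(f) \in K$ for all $f$ in this ideal.

Throughout, $S = \F_p[u,v]$. By Suslin's theorem \cite{Su77}, $E_n(S) = \SL_n(S)$ for $n \geq 3$, and this group is finitely generated. We use the finite-dimensional subspaces
\[ V_{m,\ell} = \{f \in S \;|\; \deg_u f < m,\ \deg_v f < \ell\}, \qquad T_r = \{f \in S \;|\; \deg f < r\}, \]
where $\deg$ is total degree, and we abbreviate $V_r = V_{r,r}$. Thus $T_r \subset V_r \subset T_{2r}$. For a subspace $A \subset S$, let $A^2$ be the span of the products $fg$ with $f,g \in A$.

The letter $C$ denotes a positive constant, which may change from line to line. In Section~\ref{sec:Commuting} it depends only on $|\Sigma|$. Afterwards it may also depend on $p$ and on the action under study.

\section{Products of commuting automorphisms}
\label{sec:Commuting}

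Fix a subshift $X$. The \emph{front} of a pair of distinct points $x,x' \in X$ is
\[ \varphi(x,x') = \min\{|i| \;:\; x_i \neq x'_i\}. \]

\begin{lemma}
\label{lem:Front}
\begin{enumerate}
\item For real $B \geq 0$, we have $\rad \alpha \leq B$ if and only if $|\varphi(\alpha x,\alpha x') - \varphi(x,x')| \leq B$ for all $x \neq x'$.
\item For each $r \geq 1$, the pairs $x \neq x'$ can be divided into at most $e^{Cr}$ \emph{types} so that, for every $\alpha$ of radius at most $2r$, the number $\varphi(\alpha x,\alpha x') - \varphi(x,x')$ depends only on $\alpha$ and the type of $(x,x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rad\alpha \leq B$, then neither $\alpha$ nor $\alpha^{-1}$ can decrease the front by more than $B$. Conversely, suppose the inequality holds. If $x \neq x'$ agree at all $i$ with $|i| \leq B$, then $\varphi(x,x') > B$. Their images under $\alpha^{\pm1}$ then have positive front, and so agree at $0$.

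For the second item, put $\varphi = \varphi(x,x')$. Let the type consist of the number $\min(\varphi,2r)$ and the four words of length $8r+1$ that appear in $x$ and $x'$ centered at $\varphi$ and at $-\varphi$. The new front is the least $k \geq 0$ in $[\varphi-2r,\varphi+2r]$ such that $\alpha x$ and $\alpha x'$ differ at $k$ or $-k$. The type determines all the symbols involved, and hence determines $k - \varphi$.
\end{proof}

In the next lemma, each factor becomes very short after conjugation by one of a few longer automorphisms. Grouping the factors by conjugator gives the bound $t\lambda + 2Nr$. The lemma improves the term $t\lambda$ when $t$ is much larger than $r$.

\begin{lemma}
\label{lem:Commuting}
Let $\alpha_1,\ldots,\alpha_t \in \Aut(X)$ commute and satisfy $\alpha_j^p = \mathrm{id}$. Let $\beta_1,\ldots,\beta_N \in \Aut(X)$, let $\nu : \{1,\ldots,t\} \to \{1,\ldots,N\}$, and let $1 \leq \lambda \leq r$ be integers. Suppose that
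\[ \rad \beta_s \leq r \quad\mbox{and}\quad \rad\big(\beta_{\nu(j)}\,\alpha_j^c\,\beta_{\nu(j)}^{-1}\big) \leq \lambda \]
for all $s$, all $j$ and all $c \in \F_p$. Then
\[ \rad(\alpha_1\cdots\alpha_t) \leq C\big(\lambda\, t^{3/4} r^{1/4} + r\sqrt{tN}\big). \]
\end{lemma}

\begin{proof}
Fix $x \neq x'$. For $k \in \F_p^t$ write $\alpha^k = \prod_j \alpha_j^{k_j}$, and put
\[ F(k) = \varphi(\alpha^k x,\alpha^k x'), \qquad F_s(k) = \varphi(\beta_s\alpha^k x,\beta_s\alpha^k x'). \]
Then $|F - F_s| \leq r$. Let $\delta_j$ be the $j$th basis vector of $\F_p^t$, and define
\[ \Delta_j(k) = \frac1p \sum_{c \in \F_p} \big(F_{\nu(j)}(k + c\delta_j) - F_{\nu(j)}(k)\big). \]
Since $\beta_{\nu(j)}\alpha_j^c = (\beta_{\nu(j)}\alpha_j^c\beta_{\nu(j)}^{-1})\beta_{\nu(j)}$, we have $|\Delta_j| \leq \lambda$. The same identity shows that $\beta_{\nu(j)}\alpha_j^c$ has radius at most $2r$. By Lemma~\ref{lem:Front}, the whole vector $(\Delta_1(k),\ldots,\Delta_t(k))$ is therefore determined by the type of $(\alpha^kx,\alpha^kx')$. So it ranges over a set $\mathcal D \subset [-\lambda,\lambda]^t$ with at most $e^{Cr}$ elements.

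We now interpolate between $k=0$ and a uniformly random $k$. For $\theta \in [0,1]$, let $\varepsilon_1,\ldots,\varepsilon_t$ be independent bits, each equal to $1$ with probability $\theta$. Given these, let $k_j = 0$ if $\varepsilon_j = 0$, and choose $k_j$ uniformly and independently in $\F_p$ if $\varepsilon_j = 1$. Put $m(\theta) = \EE F(k)$. For $0 < \theta < 1$ and a function $H$ of $k$, put
\[ D_jH = \EE[H \mid \varepsilon_j = 1] - \EE[H \mid \varepsilon_j = 0] = \frac{\EE[(\varepsilon_j - \theta)H]}{\theta(1-\theta)}. \]
Differentiating the product measure gives
\begin{equation}
\label{eq:Russo}
m'(\theta) = \sum_j D_jF = \sum_j D_jF_{\nu(j)} + \sum_s \sum_{j \in \nu^{-1}(s)} D_j(F - F_s).
\end{equation}

Consider the first sum on the right. Given $\varepsilon_j = 1$, the coordinate $k_j$ is already uniform, so $\Delta_j$ has mean $0$. Given $\varepsilon_j = 0$, the mean of $\Delta_j$ is $D_jF_{\nu(j)}$. Hence $|D_jF_{\nu(j)}| \leq \lambda$ and $D_jF_{\nu(j)} = -D_j\Delta_j$. It follows that
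\[ \theta(1-\theta)\Big|\sum_j D_jF_{\nu(j)}\Big| \leq \EE \max_{d \in \mathcal D} \Big|\sum_j (\varepsilon_j - \theta)d_j\Big| \leq \lambda\sqrt{\tfrac t2 \log(2|\mathcal D|)} \leq C\lambda\sqrt{tr}. \]
The middle step is the standard bound on the maximum of finitely many sub-Gaussian variables: by Hoeffding's lemma, each sum has variance proxy $t\lambda^2/4$. Taking the geometric mean of this estimate and the trivial bound $t\lambda$, we get
\[ \Big|\sum_j D_jF_{\nu(j)}\Big| \leq \frac{C\lambda\,t^{3/4}r^{1/4}}{\sqrt{\theta(1-\theta)}}. \]

For the second sum in \eqref{eq:Russo}, let $t_s = |\nu^{-1}(s)|$. Its absolute value is at most
\[ \sum_s \frac{r}{\theta(1-\theta)}\, \EE\Big|\sum_{j \in \nu^{-1}(s)}(\varepsilon_j - \theta)\Big| \leq \sum_s \frac{r\sqrt{t_s}}{\sqrt{\theta(1-\theta)}} \leq \frac{r\sqrt{tN}}{\sqrt{\theta(1-\theta)}}. \]

Both bounds are integrable over $(0,1)$. So $m(0) = \varphi(x,x')$ is within $C(\lambda t^{3/4}r^{1/4} + r\sqrt{tN})$ of $m(1)$, which is the average of $F$ over $\F_p^t$. Applying $\alpha_1\cdots\alpha_t$ to the pair $(x,x')$ translates $F$, and so leaves this average unchanged. The fronts of the two pairs thus differ by at most twice the bound, and Lemma~\ref{lem:Front} finishes the proof.
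\end{proof}

\section{The main technical result}
\label{sec:Main}

In this section we prove Theorem~\ref{thm:Linear}. Fix an action of $\SL_3(S)$ by automorphisms of a subshift $X$, and write matrices for the automorphisms they induce. For $f \in S$ and finite $W \subset S$, put
\[ \|f\| = \max_{i \neq j} \rad e_{ij}(f), \qquad \|W\| = \max_{f \in W}\|f\|, \qquad \rho(r) = r + \|V_r\|. \]
The goal is $\rho(r) \leq Cr$. The relations between elementary matrices give
\begin{equation}
\label{eq:Norm}
\|f+g\| \leq \|f\| + \|g\|, \qquad \|fg\| \leq 2\|f\| + 2\|g\|, \qquad \|f\| \leq \rad e_{ij}(f) + C
\end{equation}
for every $i \neq j$.

\subsection{A subquadratic bound}

\begin{lemma}
\label{lem:Horner}
For all $k,m,\ell \geq 1$ we have $\|V_{km,\ell}\| \leq Ck(m + \|V_{m,\ell}\|)$, and likewise with the two variables exchanged.
\end{lemma}

\begin{proof}
Let $\Theta \in \SL_3(S)$ be the block diagonal matrix with blocks $\left(\begin{smallmatrix} u & -1 \\ 1 & 0\end{smallmatrix}\right)$ and $1$. Then
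\[ \Theta^j e_{13}(f)\Theta^{-j} = e_{13}(q_jf)\,e_{23}(q_{j-1}f), \]
where $q_{-1} = 0$, $q_0 = 1$ and $q_{j+1} = uq_j - q_{j-1}$. Since $q_j$ is monic of degree $j$ in $u$, every $f \in V_{km,\ell}$ can be written as $\sum_{i<k} q_{im}f_i$ with $f_i \in V_{m,\ell}$. The product
\[ \gamma = \prod_{i<k} \Theta^{im}e_{13}(f_i)\Theta^{-im} \]
telescopes, so $\rad\gamma \leq k\|V_{m,\ell}\| + 2km\rad\Theta$. It equals $e_{13}(f)e_{23}(g)$ for some $g$. Thus $[e_{21}(1),\gamma] = e_{23}(f)$, and \eqref{eq:Norm} gives the claim.
\end{proof}

We record three consequences:
\begin{equation}
\label{eq:Horner}
\|V_{r,1}\|, \|V_{1,r}\| \leq Cr, \qquad \rho(2r) \leq C\rho(r), \qquad \|V_{\ell,m}\|, \|V_{m,\ell}\| \leq C\lceil \ell/m\rceil\rho(m).
\end{equation}

\begin{lemma}
\label{lem:Subquadratic}
We have $\rho(r) \leq Cr^{31/16}$.
\end{lemma}

\begin{proof}
Since $\rho$ is increasing, we may assume $r = M^4$ for an integer $M$. Put $\lambda = M^3$. Call a polynomial $v^iq(u) \in V_\lambda$ a \emph{row}. By \eqref{eq:Norm} and \eqref{eq:Horner}, rows have norm at most $C\lambda$, and monomials in $V_r$ have norm at most $Cr$.

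Let $\mu_1,\ldots,\mu_N$ be the $N = M^2$ monomials $u^{a\lambda}v^{b\lambda}$ with $0 \leq a,b < M$. Any $f \in V_r$ can be written as
\[ f = \sum_{s=1}^N \sum_{i<\lambda} \mu_s f_{s,i} \]
with rows $f_{s,i}$. The number of terms is $t = M^5$. Put $\beta_s = e_{12}(-\mu_s)$ and
\[ \alpha_{s,i} = \beta_s^{-1}e_{23}(f_{s,i})\beta_s = e_{13}(\mu_sf_{s,i})\,e_{23}(f_{s,i}). \]
These elements commute and have order dividing $p$. A scalar multiple of a row is a row, so Lemma~\ref{lem:Commuting} applies, with $C\lambda$ and $Cr$ in place of $\lambda$ and $r$. It gives
\[ \rad \prod_{s,i}\alpha_{s,i} \leq C(M^{31/4} + M^{15/2}). \]
The product is $e_{13}(f)e_{23}(g)$ for some $g \in V_\lambda$. As $g$ is a sum of $\lambda$ rows, $\|g\| \leq C\lambda^2 = CM^6$. Therefore $\|f\| \leq CM^{31/4} = Cr^{31/16}$.
\end{proof}

\subsection{Local stabilizers}

A bound on the radius limits how much of the group can be seen from one coordinate of one point.

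\begin{lemma}
\label{lem:Stabilizer}
For every $x \in X$ and $r \geq 1$ there is a subspace $A_r(x) \subset V_r$ of codimension at most $C\rho(r)$ such that
\[ (e_{13}(h+h')x)_0 = (e_{13}(h)x)_0 \quad \mbox{for all } h \in V_{2r} \mbox{ and } h' \in A_r(x)^2. \]
The constant $C$ does not depend on $x$ or $r$.
\end{lemma}

\begin{proof}
The set
\[ \Gamma = \{e_{12}(f)e_{23}(g)e_{13}(h) \;|\; f,g \in V_r,\ h \in V_{2r}\} \]
is a finite group. Its elements have radius at most $w = 3\rho(2r) \leq C\rho(r)$. Let $\Gamma$ act by right translation on functions $\Gamma \to \Sigma$, and consider the function $\Phi(\gamma) = (\gamma x)_0$.

The translate of $\Phi$ by $\eta \in \Gamma$ is $\gamma \mapsto (\gamma\eta x)_0$, which is determined by $(\eta x)_{[-w,w]}$. So the stabilizer $K$ of $\Phi$ has index at most $|\Sigma|^{2w+1}$ in $\Gamma$. It follows that
\[ A_r(x) = \{f \in V_r \;|\; e_{12}(f) \in K \mbox{ and } e_{23}(f) \in K\} \]
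has codimension at most $2(2w+1)\log_p|\Sigma|$ in $V_r$. Taking commutators and products in $K$, we get $e_{13}(h') \in K$ for all $h' \in A_r(x)^2$. Now evaluate $\Phi$ at $e_{13}(h)e_{13}(h')$.
\end{proof}

\subsection{The linear bound}

The idea is that every polynomial can locally be replaced by one whose monomials lie under a hyperbola. Away from the two axes, Lemma~\ref{lem:Subquadratic} shows that this region is cheap compared with its area.

\begin{proof}[Proof of Theorem~\ref{thm:Linear}]
Fix $r \geq 1$. By Lemma~\ref{lem:Stabilizer} and \eqref{eq:Horner}, there is a number $L = C\rho(r)$ such that for all $x,x' \in X$, the space
\[ A = A_{2r}(x) \cap A_{2r}(x') \cap T_{2r} \]
has codimension at most $L$ in $T_{2r}$. Let $W$ be the span of the monomials $u^iv^j$ with
\[ i+j < 2r \quad\mbox{and}\quad (i+1)(j+1) \leq 2L. \]

We claim that $T_{2r} \subset W + A^2$. Order the monomials first by total degree and then lexicographically. At most $L$ monomials of $T_{2r}$ fail to be the leading monomial of an element of $A$; call these \emph{bad}. A monomial $u^iv^j \in T_{2r}$ outside $W$ has $(i+1)(j+1) > 2L$ ordered factorizations into two monomials. At most $L$ of these have a bad first factor, and at most $L$ have a bad second factor. Some factorization has neither, so $u^iv^j$ is the leading monomial of an element of $A^2$. Subtracting such elements repeatedly proves the claim.

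Let $f \in V_r \subset T_{2r}$, and suppose that $x$ and $x'$ agree on $[-\|W\|,\|W\|]$. Choose $g \in W$ with $f - g \in A^2$. By Lemma~\ref{lem:Stabilizer},
\[ (e_{13}(f)x)_0 = (e_{13}(g)x)_0 = (e_{13}(g)x')_0 = (e_{13}(f)x')_0. \]
The same applies to $-f$, so $\rad e_{13}(f) \leq \|W\|$. Hence
\begin{equation}
\label{eq:Cross}
\rho(r) \leq Cr + \|W\|.
\end{equation}

It remains to estimate $\|W\|$. Consider a monomial $u^iv^j \in W$ with $j \leq i$, and let $m$ be the power of $2$ with $m/2 < j+1 \leq m$. Then
\[ m/2 < i+1 \leq \ell_m, \quad\mbox{where } \ell_m = \lfloor\min(2r, 4L/m)\rfloor. \]
The case $j > i$ is symmetric. So $W$ is contained in the sum of the spaces $V_{\ell_m,m}$ and $V_{m,\ell_m}$, where $m$ runs over the powers of $2$ with $\ell_m > m/2$. By \eqref{eq:Horner} and Lemma~\ref{lem:Subquadratic}, each of these spaces has norm at most $C\ell_m m^{15/16}$.

Let $H \geq 1$. Use $\ell_m \leq 2r$ for $m \leq H$, and $\ell_m \leq 4L/m$ for $m > H$. Summing the two geometric series gives
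\[ \|W\| \leq CH^{15/16}r + CH^{-1/16}L. \]
Together with \eqref{eq:Cross}, this yields
\[ \rho(r) \leq CH^{15/16}r + CH^{-1/16}\rho(r), \]
where $C$ does not depend on $r$ or $H$. Fix $H$ so that $CH^{-1/16} \leq 1/2$. Then $\rho(r) \leq 2CH^{15/16}r$ for all $r$.
\end{proof}

\section{Functionals of linear rank}
\label{sec:Functionals}

This section is purely algebraic. For a linear functional $\chi : S \to \F_p$, let $\operatorname{rk}_r\chi$ be the rank of the bilinear form $(f,g) \mapsto \chi(fg)$ on $T_r$. Call $\chi$ \emph{finite} if it vanishes on an ideal of finite codimension. We show that the finite functionals obeying a given linear rank bound have a common nonzero annihilator.

For an ideal $J \subset S$ of finite codimension, let $\reg J$ be the least $r \geq 0$ with $T_r + J = S$. The spaces $T_r + J$ increase strictly until they reach $S$, so
\begin{equation}
\label{eq:Reg}
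\reg J \leq \dim S/J.
\end{equation}

\begin{lemma}
\label{lem:Coprime}
If $J$ contains a family of elements of $T_s$ with greatest common divisor $1$, then $\reg J \leq 2s$.
\end{lemma}

\begin{proof}
Extending scalars to an algebraic closure changes neither the hypothesis nor the conclusion. The span of the family then contains two coprime polynomials $F$ and $G$, of degrees $a,b < s$. If one of them is constant, then $J$ is the whole ring. Otherwise their homogenizations cut out a finite subscheme $Z \subset \mathbb P^2$. The Koszul resolution
\[ 0 \to \mathcal O(-a-b) \to \mathcal O(-a)\oplus\mathcal O(-b) \to \mathcal I_Z \to 0 \]
gives $H^1(\mathcal I_Z(d)) = 0$ for $d \geq a+b-2$. So the forms of degree $2s-1$ surject onto $H^0(\mathcal O_Z(2s-1))$. Restricting to the affine plane, we see that the polynomials of degree less than $2s$ surject onto the quotient ring by $(F,G)$.
\end{proof}

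The next lemma says that if $\reg J$ is comparable to $\dim S/J$, then a large part of $S/J$ lies on a curve of bounded degree.

\begin{lemma}
\label{lem:Davis}
For every $c \geq 1$ there is $r_0$ with the following property. If $r = \reg J \geq r_0$ and $\dim S/J \leq cr$, then there is a nonzero $Q \in S$ with $\deg Q \leq 12c$ and $\dim S/(J + QS) \geq r$.
\end{lemma}

\begin{proof}
Put $s = \lfloor r/3\rfloor$. For large $r$ we have $s \geq r/6$ and $\dim T_s > cr$, so $J \cap T_s \neq 0$. Let $Q$ be the greatest common divisor of $J \cap T_s$, and let $d = \deg Q < s$. Since $J \cap T_s \subset QT_{s-d}$,
\[ cr \geq \dim T_s - \dim T_{s-d} \geq ds/2, \]
and so $d \leq 12c$.

By Lemma~\ref{lem:Coprime}, the ideal $J' = \{f \;|\; Qf \in J\}$ satisfies $\reg J' \leq 2s$. Hence
\[ QS \subset QT_{2s} + J \subset T_{r-1} + J. \]
If $\reg(J+QS) \leq r-1$, then $S = T_{r-1} + J + QS = T_{r-1} + J$, contrary to $\reg J = r$. So $\reg(J+QS) \geq r$, and \eqref{eq:Reg} gives the claim.
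\end{proof}

\begin{lemma}
\label{lem:Annihilator}
For every integer $c \geq 1$ there is a nonzero $P \in S$ with the following property. If $\chi$ is finite and $\operatorname{rk}_r\chi \leq cr$ for all $r$, then $\chi(PS) = 0$.
\end{lemma}

\begin{proof}
Put $k = 2c$. Let $P_0$ be the product of $Q^k$ over the finitely many nonzero $Q \in S$ of degree at most $24c$, and let $\delta = \deg P_0$. Let $r_0$ be given by Lemma~\ref{lem:Davis} for the constant $2c$, and put $r_1 = \max(r_0,\delta)$.

Given $\chi$, define
\[ \psi(f) = \chi(P_0f), \qquad J = \{f \;|\; \psi(fS) = 0\}, \qquad r = \reg J. \]
Here $J$ is an ideal, and it has finite codimension because $\chi$ is finite. The form $\psi(fg)$ is nondegenerate on $S/J$, and $T_r$ surjects onto $S/J$. Therefore
\begin{equation}
\label{eq:Dim}
\dim S/J = \operatorname{rk}_r\psi \leq \operatorname{rk}_{r+\delta}\chi \leq c(r+\delta).
\end{equation}

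We claim that $r < r_1$. Otherwise $\dim S/J \leq 2cr$, and Lemma~\ref{lem:Davis} provides a nonzero $Q$ of degree at most $24c$ such that multiplication by $Q$ on $S/J$ has cokernel of dimension at least $r$. Its kernel has the same dimension. By nondegeneracy, we can choose $f_1,\ldots,f_r$ and $g_1,\ldots,g_r$ in $T_r$ such that $Qf_a \in J$ for all $a$, and $(\psi(f_ag_b))_{a,b}$ is the identity matrix.

Write $P_0 = Q^kP'$. For $0 \leq i,j \leq k$, the polynomials $Q^iP'f_a$ and $Q^{k-j}g_b$ lie in $T_{r+\delta}$. Consider the matrix with rows indexed by $(i,a)$, columns indexed by $(j,b)$, and entries
\[ \chi\big(Q^iP'f_a \cdot Q^{k-j}g_b\big). \]
For $i \geq j$ this entry equals $\psi(Q^{i-j}f_ag_b)$. So the blocks with $i > j$ vanish, and those with $i = j$ are identity matrices. Hence
\[ (k+1)r \leq \operatorname{rk}_{r+\delta}\chi \leq 2cr = kr, \]
a contradiction. This proves the claim.

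By \eqref{eq:Dim}, we now have $\dim S/J \leq c(r_1+\delta)$. So $J$ contains a nonzero element of $\F_p[u]$ of degree at most $c(r_1+\delta)$. Let $P_1$ be the product of all nonzero elements of $\F_p[u]$ with this degree bound. Then $P_1 \in J$, so $P = P_0P_1$ satisfies $\chi(PS) = 0$. The polynomial $P$ depends only on $c$ and $p$.
\end{proof}

\begin{example}
Finiteness cannot be dropped, and this is why we need periodic points. Let $w \in \F_p[[u^{-1}]]$ be transcendental over $\F_p(u)$, and let $\chi(f)$ be the coefficient of $u^{-1}$ in $f(u,w)$. For $f,g \in T_r$, the value $\chi(fg)$ depends on $f$ only through the coefficients of $u^{-r},\ldots,u^{r-1}$ in $f(u,w)$. Thus $\operatorname{rk}_r\chi \leq 2r$. But if $\chi(PS) = 0$, then $P(u,w)$ and $wP(u,w)$ both lie in $\F_p[u]$, which forces $P = 0$.
\end{example}

\section{Periodic points}
\label{sec:Periodic}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
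Fix an action of $\SL_3(S)$ on $X$. By Theorem~\ref{thm:Linear} and Lemma~\ref{lem:Stabilizer}, there is an integer $c$ such that $A_r(x)$ has codimension at most $cr/2$ in $V_r$, for all $x$ and $r$. Let $P$ be the polynomial that Lemma~\ref{lem:Annihilator} provides for $c$.

Let $x \in X$ satisfy $\sigma^nx = x$. The group permutes the finite set of points fixed by $\sigma^n$. Let $J_0$ be the ideal \eqref{eq:Level} attached to the kernel of this permutation action; it has finite codimension. Identify $\Sigma$ with a set of complex numbers. The function $\Psi(h) = (e_{13}(h)x)_0$ factors through the finite group $S/J_0$, so it has a Fourier expansion
\[ \Psi(h) = \sum_\chi \widehat\Psi(\chi)\,\omega^{\chi(h)}, \qquad \omega = e^{2\pi i/p}, \]
over the linear functionals $\chi : S \to \F_p$ that vanish on $J_0$. All of these are finite.

Suppose $\widehat\Psi(\chi) \neq 0$, and let $r \geq 1$. The coefficient $\widehat\Psi(\chi)$ is an average over cosets of $V_{2r}$, so there is $h_0 \in S$ with
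\[ \sum_{h \in V_{2r}} \Psi(h_0+h)\,\omega^{-\chi(h)} \neq 0. \]
Put $A = A_r(e_{13}(h_0)x)$. By Lemma~\ref{lem:Stabilizer}, the function $h \mapsto \Psi(h_0+h)$ on $V_{2r}$ is invariant under translation by $A^2$. The sum can then be nonzero only if $\chi$ vanishes on $A^2$. So the form $\chi(fg)$ on $V_r$ vanishes on $A \times A$, and its rank is at most twice the codimension of $A$. In particular $\operatorname{rk}_r\chi \leq cr$.

This holds for every $r$, so Lemma~\ref{lem:Annihilator} gives $\chi(P) = 0$ whenever $\widehat\Psi(\chi) \neq 0$. Hence $\Psi(P) = \Psi(0)$, that is, $(e_{13}(P)x)_0 = x_0$. The polynomial $P$ does not depend on $x$, and periodic points are dense. By continuity and shift-commutation, $e_{13}(P)$ acts as the identity on $X$.
\end{proof}

\section{The remaining statements from the introduction}

The positive half of Theorem~\ref{thm:Classification} needs only linear cellular automata.

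\begin{lemma}
\label{lem:Curves}
If $R$ is a finitely generated commutative $\F_p$-algebra of Krull dimension at most $1$, then $\GL_n(R) \in \mathcal G$ for all $n$.
\end{lemma}

\begin{proof}
If $R$ is finite, let $\GL_n(R)$ act cellwise on $(R^n)^\Z$. Otherwise, Noether normalization makes $R$ a finitely generated module over a subring $\F_p[t]$. Its torsion submodule $I$ is a finite ideal, and $R/I$ is free of some rank $k$. Multiplication embeds $R/I$ in the ring of $k \times k$ matrices over $\F_p[t]$.

Choose a nonzero $q \in \F_p[t]$ with $qI = 0$. Then $R/qR$ is finite and $qR \cap I = 0$. Thus
\[ \GL_n(R) \hookrightarrow \GL_{nk}(\F_p[t]) \times \GL_n(R/qR). \]
The first factor acts faithfully on $(\F_p^{nk})^\Z$, with $t$ acting as $\sigma$. The second acts faithfully and cellwise on $((R/qR)^n)^\Z$. Take the product of these actions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Classification}]
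Given a homomorphism $E_n(R) \to \Aut(\Sigma^\Z)$, let $I$ be the ideal \eqref{eq:Level} attached to its kernel. For $f,g \in R$, the substitution $u \mapsto f$, $v \mapsto g$ induces a homomorphism $\SL_3(S) = E_3(S) \to E_n(R)$. By Theorem~\ref{thm:Main}, we have $P(f,g) \in I$ for some nonzero $P$. So no two elements of $R/I$ are algebraically independent, and by Noether normalization $R/I$ has Krull dimension at most $1$.

If the homomorphism is injective, then $I = 0$. So $G \in \mathcal G$ implies that $R$ has Krull dimension at most $1$. The converse is Lemma~\ref{lem:Curves}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FP}]
By \cite{Su77,Tu83}, $\SL_5(S)$ is isomorphic to the Steinberg group $\mathrm{St}_5(S)$, which is finitely presented by \cite{KrMc99}. It is not in $\mathcal G$ by Theorem~\ref{thm:Classification}, and $\mathcal G$ is closed under commensurability \cite{KiRo90}.
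\end{proof}

\begin{example}
\label{ex:Free}
We check that $E_3(\F_p\langle u,v\rangle) \in \mathcal G$. Use the alphabet $\{u,v\} \times \F_p^3$, and never modify the first track $z \in \{u,v\}^\Z$. For $a \in \{u,v\}$ and $y \in \F_p^\Z$, let $(ay)_i = y_{i+1}$ if $z_i = a$, and $(ay)_i = 0$ otherwise. This defines an action of the free algebra by local linear operators, and hence an action of $E_3(\F_p\langle u,v\rangle)$ by automorphisms. If $z_{[0,\ell-1]}$ spells a word $w$ and $y$ is the indicator function of $\{\ell\}$, then $(fy)_0$ is the coefficient of $w$ in $f$. So the action is faithful.
\end{example}

\end{document}
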